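\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,xspace}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tO}{\tilde O}
\newcommand{\kcut}{\ensuremath{k\textsc{-Cut}}\xspace}
\newcommand{\pvc}{\textsc{Partial Cover}\xspace}

\begin{document}

\title{\textbf{Tight Bounds for the $k$-cut Problem\\ in Graphs of Every Density}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-cut problem asks for the cheapest way to split a weighted graph with $n$ vertices and $m$ edges into $k$ parts. Gupta, Harris, Lee \& Li solved it in roughly $n^k$ time. The best published bound is now $\tO(n^{k-1})$, even for sparse graphs with polynomially bounded weights. The reduction from clique, however, accounts for only $m^{\omega k/6-O(1)}$ time, where $\omega$ is the matrix multiplication exponent.

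We close this gap, up to lower-order terms in the exponent. For polynomially bounded weights, we find a minimum $k$-cut in randomized time $m^{\omega k/6+o(k)}$, which is at most $n^{0.396k+o(k)}$ on sparse graphs. We also find one in time $\lambda_k^{\omega k/3}n^{o(k)}$, where $\lambda_k$ is its weight, and we find a $(1+\eps)$-approximation in time $\eps^{-\omega k/3}n^{o(k)}$. Lowering any of these three leading exponents would give a faster algorithm for clique.

All three bounds come from one reduction. With arbitrary weights, $k$-cut reduces to $n^{o(k)}$ instances, on minors of the input graph, of the problem of cutting off single vertices. Its first ingredient is an exchange argument that lets us contract all but $o(k)$ parts of an optimal solution without knowing where they are. Its second is a method for finding the borders between the other parts, even when these borders carry a constant fraction of the optimal weight.
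\end{abstract}

\section{Introduction}

In the \kcut problem we are given a connected graph $G=(V,E,w)$ with $n$ vertices, $m$ edges and positive integer weights. We must partition $V$ into $k$ nonempty parts so that the edges between different parts have the least total weight, which we denote by $\lambda_k$. We treat $k$ as a constant and ask how the exponent of the running time grows with it.

The first polynomial bound, due to Goldschmidt and Hochbaum~\cite{GH94}, had exponent $O(k^2)$. Random contraction~\cite{KS96} and tree packing~\cite{Tho08} each brought the exponent to about $2k$. Gupta, Harris, Lee \& Li~\cite{GHLL22} then halved it: they proved that a graph has $O_k(n^k)$ minimum $k$-cuts and listed them all in $n^k(\log n)^{O(k^2)}$ time. The cycle shows that listing cannot be done much faster, even in sparse graphs.

For the task of finding one minimum $k$-cut, the known obstacle is clique. Detecting a $(k-1)$-clique among $N$ vertices reduces to \kcut with $m=O(N^2)$ and $\lambda_k=O_k(N)$~\cite{DEF03,GLL18b}, and the classical algorithm for clique takes $N^{\omega k/3+O(1)}$ time~\cite{NP85}. So clique accounts for running times of about $m^{\omega k/6}$ and $\lambda_k^{\omega k/3}$, and of about $\eps^{-\omega k/3}$ for a $(1+\eps)$-approximation. For large weights, a conjecture on weighted clique suggested that the exponent $k$ was needed, but Alman and Vassilevska Williams have refuted that conjecture~\cite{AV26}.

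Recent algorithms remain well above these bounds:
\begin{enumerate}
\item For weighted graphs, Li and Vaughn~\cite{LV26} obtained $\tO(n^{k-2}m)$ time and Vaughn~\cite{Vau26} obtained $\tO(n^{k-1})$. Both exponents are $k-1$ when $m=O(n)$.
\item For simple unweighted graphs, He and Li~\cite{HL22} lowered the exponent to $(1-\delta)k+O(1)$ for some $\delta>0$, and suggested that $\omega k/3$ may be the truth. Li and Vaughn~\cite{LV26} reached about $6k/7$.
\item Lokshtanov, Saurabh and Surianarayanan~\cite{LSS20} gave an exact algorithm with runtime $\lambda_k^{O(k)}n^{O(1)}$ and an approximation scheme with runtime $(k/\eps)^{O(k)}n^{O(1)}$. In the near-linear versions of~\cite{LV26}, the dependence is $\lambda_k^{6k-6}$ and $\eps^{-(18k-18)}$.
\end{enumerate}

We show that clique is the only obstacle in each of these settings. Below, $\omega$ is any constant for which $N\times N$ matrices can be multiplied in $O(N^\omega)$ time. A quantity is \emph{polynomially bounded} if it is at most $n^C$ with $C$ independent of $k$. Our algorithms are randomized and succeed with high probability.

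\begin{theorem}[Main]\label{thm:main}
For polynomially bounded weights, a minimum $k$-cut can be found in time $m^{\omega k/6+o(k)}$.
\end{theorem}

Thus \kcut on $m$ edges costs as much as clique on $\sqrt m$ vertices. With $\omega<2.372$~\cite{ADV25}, the exponent of $n$ on sparse graphs falls from $k-1$ to $0.396k+o(k)$. The bound $9/4$ on the matrix multiplication exponent announced in~\cite{Ope26} makes it $3k/8+o(k)$.

\begin{theorem}[Time Versus Accuracy]\label{thm:approx}
For arbitrary weights and polynomially bounded $1/\eps\ge1$, a $k$-cut of weight at most $(1+\eps)\lambda_k$ can be found in time $\eps^{-\omega k/3}n^{o(k)}$.
\end{theorem}

\begin{corollary}[Small Cuts and Simple Graphs]\label{cor:small}
If $\lambda_k$ is polynomially bounded, a minimum $k$-cut can be found in time $\lambda_k^{\omega k/3}n^{o(k)}$. In a simple unweighted graph, it can be found in time $(m/n)^{\omega k/3}n^{o(k)}$.
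\end{corollary}

These results follow from a reduction that uses no matrix multiplication. In the \pvc problem we are given a weighted graph, a set $U$ of vertices and an integer $\ell$. We must choose $\ell$ vertices of $U$ so that the edges touching them have the least total weight. This is the version of \kcut in which only single vertices may be cut off.

\begin{theorem}[Reduction to Single Vertices]\label{thm:reduction}
With arbitrary weights, \kcut on $G$ reduces in randomized time $n^{o(k)}$ to instances of \pvc with $\ell<k$ on minors of $G$.
\end{theorem}

Every $o(k)$ term above is $O(k^{0.94})$. So our bounds improve on earlier ones only for large $k$, and Theorem~\ref{thm:approx} is meant for polynomially small $\eps$: it is not a fixed-parameter algorithm. Section~\ref{sec:final} gives the formal statements, in which $\omega/3$ may be replaced by any constant $c\ge1/2$ achievable for clique. It also proves the converse.

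\subsection{Our Techniques}

Fix a minimum $k$-cut $K$. To \emph{guess} an object means to try every possibility for it. We can afford to guess $o(k)$ vertices, whereas the usual description of $K$, by the edges it cuts in a spanning tree, has $\Theta(k)$ entries. Algorithm~\ref{alg} shows the plan.

\begin{algorithm}[H]
\caption{Minimum $k$-cut}\label{alg}
\begin{algorithmic}[1]
\State Contract $G$ so that every part of $K$ is a single vertex, apart from $h=o(k)$ \emph{hosts}.
\State Partition the vertices into $h$ classes, each containing one host.
\State Delete the edges between classes, and choose $k-h$ vertices by solving \pvc.
\State Return the lightest $k$-cut obtained over all guesses made in Steps 1 and 2.
\end{algorithmic}
\end{algorithm}

The separation of a $k$-cut into a border and single-vertex islands comes from work on simple graphs~\cite{Li19,HL22}, where it rests on the Kawarabayashi--Thorup decomposition~\cite{KT19}. \pvc was used to approximate \kcut in~\cite{GLL18a}. What is new is that Steps 1 and 2 can be carried out exactly, for any weights, in time $n^{o(k)}$.

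\subsubsection{Shrinking the Parts}

Consider a cycle with distinct edge weights, where $K$ consists of the $k$ lightest edges. If we guess the weight of the heaviest of these and contract every heavier edge, then each part becomes a vertex. One number has located all $k$ parts.

In general, let $\sigma_r$ be the most that can be saved by merging $r$ parts of $K$. Call a set \emph{solid} if, for each small $r$, splitting it into $r$ pieces costs more than $\sigma_r$. Nearly every part is solid, since otherwise we could split it, merge elsewhere, and improve $K$. Conversely, a solid set cannot meet exactly $r$ parts for a small $r\ge2$, because $K$ would split it at cost at most $\sigma_r$. A solid set may still meet many parts, but $o(k)$ guessed vertices hit all such sets that we need to consider. We contract the remaining ones. This resembles the principal partition of a graph~\cite{Nar91}, with a separate price for each small number of pieces.

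\subsubsection{Separating the Hosts}

Although there are few hosts, the border between them can be heavy. For example, two hosts may be joined by $\Theta(k)$ long strands, each blocked somewhere by a few single-vertex parts. Listing all cuts as heavy as this border would take $n^{\Theta(k)}$ time.

Instead we find the cheapest way to block each strand on its own. Suppose this disagrees with $K$ on many strands. On half of them, use both blockages; each time, the stretch between the two becomes an extra component. On the other half, use neither. The total cost does not increase, and we lose only the separation between the hosts. This gives $k+1$ components for the price of $k$, which is impossible.

To find the strands in a general graph, we sample a skeleton in which $K$ has $O_k(\log n)$ edges and decompose it hierarchically. The combination of sampling, decomposition and tree packing follows~\cite{LSS20} (see also~\cite{LV26}), where it gives an approximation. The sampling error does not affect our answer, because the contradiction above has a whole component to spare.

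\subsubsection{Choosing the Single Vertices}

A vertex of degree above $\sqrt m$ can be chosen in $O(\sqrt m)$ ways. A star whose center has smaller degree can be chosen in $O(\sqrt m)$ ways per vertex. Solution vertices covered by such units can be divided into three lists and combined by triangle detection, as in~\cite{NP85}. The degree threshold is a standard device~\cite{AYZ97}. Hall's theorem shows that the uncovered vertices have so few neighbors in the solution that we can guess those neighbors outright.

\subsection{Outline}

Section~\ref{sec:prelim} collects definitions and the results we quote. Sections~\ref{sec:shrink} and~\ref{sec:hosts} carry out Steps 1 and 2. Section~\ref{sec:cover} solves \pvc using an algorithm for clique. Section~\ref{sec:final} combines these and shows that the resulting bounds are tight.

\section{Definitions and Basic Tools}\label{sec:prelim}

We assume that $k$ exceeds a suitable absolute constant, since otherwise known algorithms meet our bounds. Running times omit factors that depend only on $k$, and a fixed polynomial in the bit length of the weights. The exponent in $\polylog(n)$ may depend on $k$; any such factor is $O_k(n)$. Constants in exponents of $n$ and $m$ do not depend on $k$. A branch with wrong guesses is abandoned if one of its steps cannot be carried out in the stated time.

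An \emph{$r$-cut} is a partition of the vertices into $r$ nonempty parts. We write $\lambda_r(G)$ for the least weight of an $r$-cut, and set it to $\infty$ if $G$ has fewer than $r$ vertices. For a partition or vertex set $K$, let $\partial_G K$ be the set of edges of $G$ crossing it. Parallel edges of a weighted graph are merged by adding their weights, so $n-1\le m\le n^2$. A number $\Lambda$ with $\lambda_k\le\Lambda\le2\lambda_k$ can be computed in polynomial time~\cite{SV95}.

We quote three further results.

\begin{theorem}[\cite{Tho08}]\label{thm:thorup}
In polynomial time one can list spanning trees of a connected graph so that each minimum $k$-cut crosses one of them in at most $2k-2$ edges. Also, $\lambda_r$ can be computed deterministically in time $n^{O(r)}$ in any weighted graph.
\end{theorem}

\begin{theorem}[\cite{GHLL22}]\label{thm:count}
For $\alpha\ge1$, a connected graph has at most $n^{\alpha r}r^{O(\alpha r^2)}$ many $r$-cuts of weight at most $\alpha\lambda_r$.
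\end{theorem}

\begin{theorem}[\cite{Rac02,HHR03,RST14}]\label{thm:racke}
Let $H$ be a connected unweighted multigraph on $V$. In randomized polynomial time one can compute a laminar family $\mathcal L$ of depth $O(\log n)$, containing $V$ and all singletons, with the following property with probability at least $0.9$. View $\mathcal L$ as a rooted tree, and give the edge above $X$ capacity $|\partial_H X|$. Then for every $S\subseteq V$, some set of tree edges of total capacity at most $q|\partial_H S|$ separates the leaves in $S$ from the other leaves. Here $q=(\log n)^{O(1)}$.
\end{theorem}

Given a spanning tree $T$, we order $V$ by a preorder traversal of $T$. A \emph{run} of a partition is a maximal interval of this order that lies inside one part.

\begin{proposition}\label{prop:runs}
A partition that crosses at most $2k-2$ edges of $T$ has at most $4k$ runs.
\end{proposition}
\begin{proof}
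A depth-first traversal uses each tree edge twice. It must use a crossing edge between the last vertex of one run and the first vertex of the next.
\end{proof}

The next lemma is a form of Karger's skeleton construction~\cite{Kar99}.

\begin{lemma}\label{lem:skeleton}
Let $K$ be a minimum $k$-cut that crosses at most $2k-2$ edges of a spanning tree $T$. Given $G$ and $T$, we can build in polynomial time an unweighted multigraph $H\supseteq T$ on $V$ and a number $s=O_k(\log n)$ such that, with probability at least $0.9$,
\begin{equation}\label{eq:skeleton}
|\partial_H K|\le s\qquad\text{and}\qquad |\partial_H K|<\lambda_{k+1}(H).
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta=1/(5k^2)$. Merging the two most heavily joined parts of a $(k+1)$-cut saves at least a $1/k^2$ fraction of its weight. Hence $\lambda_{k+1}\ge(1+5\eta)\lambda_k$. Lower every weight above $2\Lambda$ to $2\Lambda$. This leaves the weight of $K$ unchanged, and the new minimum $(k+1)$-cut weight $\lambda'$ is still at least $(1+5\eta)\lambda_k$.

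Set $p=A\ln n/\Lambda$, where $A$ is large in terms of $k$. Independently replace each edge $e$ by $\lfloor pw(e)\rfloor$ or $\lceil pw(e)\rceil$ copies, with mean $pw(e)$. By the Chernoff bound, $K$ receives at most $(1+\eta)p\lambda_k$ edges with probability at least $0.95$. A $(k+1)$-cut of weight $\alpha\lambda'$ receives fewer than $(1-\eta)p\lambda'$ edges with probability at most $n^{-\alpha\eta^2A/4}$. Group these cuts by $\lfloor\alpha\rfloor$ and apply Theorem~\ref{thm:count}. For large $A$, the failure probabilities sum to at most $0.05$.

Finally add the edges of $T$, of which at most $2k\le\eta p\lambda_k$ cross $K$. Then
\[
|\partial_HK|\le(1+2\eta)p\lambda_k<(1-\eta)(1+5\eta)p\lambda_k\le\lambda_{k+1}(H),
\]
and we may take $s=2A\ln n$.
\end{proof}

\section{Shrinking Most Parts to Single Vertices}\label{sec:shrink}

From now on let $h=\lceil24k^{4/5}\rceil$, so that $h<k$. In this section we carry out Step 1.

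\begin{theorem}\label{thm:shrink}
In deterministic time $n^{O(k^{4/5})}$ we can list graphs obtained from $G$ by contracting edges, such that one of them has a $k$-cut of weight $\lambda_k(G)$ in which all but at most $h$ parts are single vertices.
\end{theorem}

To choose the contractions, we break ties by giving the $i$th edge weight $2^{m+1}w(e_i)+2^i$. The original weights are restored afterwards. Distinct edge sets now have distinct weights. Each part of a minimum $k$-cut is connected, since otherwise we could split it for free and then merge two adjacent parts. So there is now a unique minimum $k$-cut $K$, and it is also minimum for the original weights.

Guess a tree for $K$ from Theorem~\ref{thm:thorup}, so that $K$ has at most $4k$ runs. Let $g=\lceil k^{1/5}\rceil$. A \emph{candidate} is a nonempty union of at most $g$ intervals of the order. The \emph{markers} are the first vertices of the runs numbered $g,2g,3g,\dots$, and there are at most $4k/g$ of them.

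For $2\le r\le g^2$, choose a set $I_r$ of $r$ parts of $K$ that maximizes the total weight of edges between distinct parts in $I_r$. Let $\sigma_r$ be this weight. We call a set $S$ \emph{solid} if
\[
\lambda_r(G[S])>\sigma_r\qquad\text{for all }2\le r\le g^2.
\]

\begin{lemma}\label{lem:safe}
A solid candidate that contains no marker lies inside one part of $K$.
\end{lemma}
\begin{proof}
An interval that meets $g+1$ runs contains the first vertices of $g$ consecutive runs, and hence contains a marker. So a candidate $S$ without markers meets $r\le g^2$ parts. Suppose $r\ge2$. Then $K$ induces an $r$-cut of $G[S]$, all of whose edges run between these $r$ parts. Its weight is at most $\sigma_r$, so $S$ is not solid.
\end{proof}

\begin{lemma}\label{lem:most}
All but at most $h$ parts of $K$ are solid candidates that contain no marker.
\end{lemma}
\begin{proof}
Let $P$ be a part outside $I_r$. If we merge the parts in $I_r$ and split $P$ into $r$ pieces, we get a $k$-cut different from $K$. It is strictly heavier, so $\lambda_r(G[P])>\sigma_r$. Thus every part outside $\bigcup_rI_r$ is solid, and this union has at most $g^4$ members.

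At most $4k/g$ parts consist of more than $g$ runs, and at most $4k/g$ contain a marker. The number of exceptions is therefore at most $g^4+8k/g\le24k^{4/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shrink}]
There are $n^{O(g)}$ candidates. Compute $\lambda_r(G[S])$ for each candidate $S$ and each $2\le r\le g^2$, in total time $n^{O(g^2)}$. For each $r$, sort these values and guess the position of $\sigma_r$ among them. This gives $n^{O(g^3)}$ possibilities in all, and determines which candidates are solid. Also guess the markers, in $n^{O(k/g)}$ ways.

Contract every solid candidate that contains no marker. Solid sets are connected, since $\lambda_2(G[S])>0$, so these are edge contractions. For the correct guesses, $K$ survives by Lemma~\ref{lem:safe}, and all but at most $h$ of its parts become vertices by Lemma~\ref{lem:most}.
\end{proof}

\section{Separating the Hosts}\label{sec:hosts}

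Now suppose that $G$ has a minimum $k$-cut $K$ consisting of $h$ parts $P_1,\dots,P_h$, called \emph{hosts}, and $k-h$ single vertices. (A host may also be a single vertex.) A map $\beta:V\to[h]$ \emph{fits} $K$ if it takes the value $i$ on all of $P_i$, for each $i$. Its values on the other vertices are unrestricted.

\begin{theorem}\label{thm:hosts}
In randomized time $n^{O(k^{14/15}\log k)}$ we can list maps $V\to[h]$ such that, with probability at least $1/2$, one of them fits $K$.
\end{theorem}

Guess a tree $T$ for $K$ from Theorem~\ref{thm:thorup}. Build $H$ by Lemma~\ref{lem:skeleton}, and build $\mathcal L$ for $H$ by Theorem~\ref{thm:racke}. With probability at least $1/2$ both constructions succeed, and we assume this for the rest of the section.

We encode $K$ by the labeling $\phi:V\to[h]\cup\{*\}$ that is $i$ on $P_i$ and $*$ elsewhere. Such a labeling \emph{cuts} an edge if the endpoints have different labels or if either is labeled $*$. Thus $\phi$ cuts exactly the edges that cross $K$. Fix a \emph{seed} $z_i\in P_i$ for each host, and let $L=\lceil k^{1/15}\rceil$.

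\subsection{Clusters and Pieces}

Each host is connected in $H$, since otherwise deleting $\partial_HK$ would leave more than $k$ components, contrary to~\eqref{eq:skeleton}. Starting from the hosts, repeatedly give an unlabeled vertex the label of a labeled neighbor in $H$. As $H$ is connected, this produces a map $\beta_0:V\to[h]$ that fits $K$ and whose classes are connected in $H$. It is constant on each part of $K$, so at most $s$ edges of $H$ join different classes. We use $\beta_0$ only in the analysis.

Let $b=\lceil2qs\rceil=\polylog(n)$. A \emph{cluster} is a set $X\in\mathcal L$ with $|\partial_HX|\le b$. The clusters form a tree rooted at $V$, and the words \emph{parent} and \emph{child} will refer to this tree. The \emph{home} of a vertex is the smallest cluster that contains it.

\begin{lemma}\label{lem:default}
Each cluster $X$ has a label $\mu(X)\in[h]$ such that $\beta_0=\mu(X)$ on every vertex with home $X$, and on all of $Y$ for all but at most $b$ children $Y$ of $X$.
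\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:racke} to each class of $\beta_0$, and let $\Phi$ be the union of the resulting sets of tree edges. Its capacity is at most $2qs\le b$. All capacities are at least one, so $|\Phi|\le b$. Moreover, $\Phi$ contains no edge above a member of $\mathcal L$ that is not a cluster.

After $\Phi$ is deleted from the tree of $\mathcal L$, the leaves in the component of $X$ share one value of $\beta_0$. Let $\mu(X)$ be this value, or any value if there are no such leaves. A vertex with home $X$ lies in this component. So does every vertex of a child $Y$, unless $\Phi$ contains the edge above $Y$ or an edge below $Y$. The latter happens for at most $b$ children.
\end{proof}

Call a cluster $X$ \emph{open} if it contains a seed or if $\phi$ cuts more than $L$ edges of $T[X]$. The root is open, and so is the parent of any open cluster. The minimal open clusters are disjoint, so there are at most $h+2k/L$ of them. We guess them, which determines all $O((h+k/L)\log n)$ open clusters. We also guess $\mu(X)$ for every open $X$. The number of possibilities is
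\begin{equation}\label{eq:open}
n^{O(h+k/L)}\cdot h^{O((h+k/L)\log n)}=n^{O((h+k/L)\log k)}.
\end{equation}

A \emph{piece} is a maximal cluster that is not open. The pieces are disjoint, they contain no seeds, and their parents are open. A vertex in no piece has an open home, so we already know its value of $\beta_0$. A \emph{portal} of a piece $Y$ is a vertex of $Y$ incident to $\partial_HY$. Each piece has at most $b$ portals.

\subsection{Locating the Pieces That Matter}

A vertex $v$ in a piece with parent $X$ is \emph{deviant} if $\beta_0(v)\ne\mu(X)$. Few pieces contain deviant vertices, but we cannot afford to guess them. We find them using the connectivity of the classes of $\beta_0$.

\begin{lemma}\label{lem:suspect}
Given the open clusters, we can compute in polynomial time a set of $\polylog(n)$ pieces, called \emph{suspect}, that together contain all deviant vertices.
\end{lemma}
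\begin{proof}
Fix an open cluster $X$, and list in preorder the portals of all pieces with parent $X$. Define a graph $\Gamma_X$ on these portals. Two of them are adjacent if they are at most $b^2$ positions apart in the list, or lie in the same piece, or are adjacent in $H$. Its maximum degree is $O(b^2)$.

Call a portal an \emph{anchor} if it is incident to $\partial_HX'$ for some open cluster $X'$. There are $\polylog(n)$ anchors. Declare a piece with parent $X$ suspect if one of its portals is within distance $8k$ of an anchor in $\Gamma_X$. Over all open $X$, this gives $\polylog(n)$ pieces.

Let $v$ be a deviant vertex in a piece $Y$ with parent $X$. Take a path in $H$ from $v$ to a seed, along which $\beta_0$ is constant. Follow it until it first leaves the union of the pieces with parent $X$. The vertex it reaches does not have home $X$, because its label is not $\mu(X)$. That vertex therefore lies outside $X$ or in an open child of $X$, and the vertex before it is an anchor. The portals visited up to that point are deviant, the first lies in $Y$, and consecutive ones are adjacent in $\Gamma_X$. So a portal of $Y$ is joined to an anchor by a path of deviant portals in $\Gamma_X$.

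It remains to bound the length of a shortest such path. By Lemma~\ref{lem:default}, the list has at most $b^2$ deviant portals. The portals in one run of $K$ are consecutive in the list, and if one of them is deviant then all are. In that case they form a clique of $\Gamma_X$. By Proposition~\ref{prop:runs}, at most $4k$ such cliques cover the deviant portals. A shortest path uses at most two vertices from each, so $Y$ is suspect.
\end{proof}

\subsection{Filling In the Suspect Pieces}

Guess $\phi$ on all portals of suspect pieces. There are $\polylog(n)$ such portals and $\phi$ is constant on each of at most $4k$ intervals, so there are $\polylog(n)$ possibilities. Also guess how many vertices of each suspect piece are labeled $*$. These numbers sum to less than $k$, so again there are $\polylog(n)$ possibilities.

A \emph{completion} of a suspect piece $Y$ is a labeling $Y\to[h]\cup\{*\}$ that agrees with $\phi$ on the portals, uses $*$ as often as $\phi$ does on $Y$, and cuts at most $L$ edges of $T[Y]$. The restriction of $\phi$ is a completion, since $Y$ is not open.

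Because $T\subseteq H$, each component of $T[Y]$ contains a portal. So a completion is determined by the tree edges it cuts and the labels of their endpoints, and we can list all $O_k(n^L)$ completions. Let $\psi_Y$ be one that cuts the fewest edges of $H[Y]$. Call $Y$ \emph{bad} if $\phi$ and $\psi_Y$ give some vertex two different labels from $[h]$.

\begin{lemma}\label{lem:bad}
Fewer than $2h(2L+1)$ pieces are bad.
\end{lemma}
\begin{proof}
For a bad piece $Y$, let $F_Y$ be the set of edges of $H[Y]$ cut by $\phi$ but not by $\psi_Y$, and let $F'_Y$ be the set cut by $\psi_Y$ but not by $\phi$. The choice of $\psi_Y$ gives $|F'_Y|\le|F_Y|$.

Let $j_Y$ be the number of vertices of $Y$ labeled $*$ by $\phi$ but not by $\psi_Y$. Equally many are labeled $*$ by $\psi_Y$ but not by $\phi$. None of these vertices is a portal. In particular, each vertex of the first kind is incident to an edge of $T[Y]$ cut by $\phi$, so $j_Y\le2L$.

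Suppose the lemma fails. Then some $2h$ bad pieces share one value $j_Y=j$. Let $\mathcal A$ consist of the $h$ of them with the smallest $|F_Y|$, and let $\mathcal B$ consist of the other $h$. Define
\[
D=\Bigl(\partial_HK\setminus\bigcup_{Y\in\mathcal B}F_Y\Bigr)\cup\bigcup_{Y\in\mathcal A}F'_Y.
\]
Then $|D|\le|\partial_HK|$. We exhibit disjoint nonempty sets that no edge of $H-D$ leaves.
\begin{enumerate}
\item Each of the $k-h$ vertices labeled $*$ by $\phi$ is isolated in $H-D$, unless it lies in some $Y\in\mathcal B$ and $\psi_Y$ does not label it $*$. This gives $k-h-hj$ sets.
\item Let $Y\in\mathcal A$. Then $D$ contains every edge of $H[Y]$ cut by $\phi$ or by $\psi_Y$. The $j$ vertices labeled $*$ only by $\psi_Y$ are not portals, so they are isolated. This gives $hj$ sets.
\item Let $Y\in\mathcal A$. As $Y$ is bad, the set $\{v\in Y:\phi(v)=i,\ \psi_Y(v)=i'\}$ is nonempty for some distinct $i,i'\in[h]$. It contains no portal, so each edge leaving it lies in $H[Y]$ and is cut by $\phi$ or by $\psi_Y$. This gives $h$ sets.
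\end{enumerate}
These are $k$ sets in all, and none contains the seed $z_1$. Hence $H-D$ has at least $k+1$ components, and $\lambda_{k+1}(H)\le|\partial_HK|$. This contradicts~\eqref{eq:skeleton}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hosts}]
We define $\beta$ as follows. A vertex with open home $X$, or in a non-suspect piece with parent $X$, receives $\mu(X)$. By Lemmas~\ref{lem:default} and~\ref{lem:suspect}, this is its value under $\beta_0$.

Guess which suspect pieces are bad, and guess $\phi$ on each of them from among its completions. By Lemma~\ref{lem:bad}, there are $n^{O(hL^2)}$ possibilities. On each other suspect piece $Y$, use $\psi_Y$ wherever it is not $*$. Fewer than $k$ vertices then remain, and we guess $\phi$ on them. Wherever we have guessed $\phi$, we use its value, replacing $*$ by $1$.

For the correct guesses, every vertex of $P_i$ receives the label $i$. Together with~\eqref{eq:open}, the total time is $n^{O(hL^2+(h+k/L)\log k)}=n^{O(k^{14/15}\log k)}$.
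\end{proof}

\section{Choosing the Single Vertices}\label{sec:cover}

Call $c$ a \emph{clique exponent} if, for some fixed $t\ge3$, a randomized algorithm finds a $t$-clique in an $N$-vertex graph, when one exists, in time $O(N^{ct})$. Call $c$ a \emph{weighted clique exponent} if the same holds for finding a $t$-clique of minimum total edge weight. Triangle detection by matrix multiplication shows that $\omega/3$ is a clique exponent. Throughout this section we fix such a $c\ge1/2$ and its $t$. Necessarily $ct\ge2$, and constants in exponents may depend on $t$.

If $a(v)$ is the weighted degree of $v$, then \pvc asks us to minimize
\begin{equation}\label{eq:cover}
\sum_{v\in X}a(v)-\sum_{\{u,v\}\subseteq X}w(u,v)\qquad\text{over }X\subseteq U,\ |X|=\ell.
\end{equation}
We solve this for any nonnegative integers $a(v)$ and $w(u,v)$, where $|U|\le n$ and $\ell\le k$. Let $W\ge 2$ bound these integers, and call a pair with $w(u,v)>0$ an edge. In the bounds below, the factor $W^{O(1)}$ can be omitted when $c$ is a weighted clique exponent.

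We begin with color-coding~\cite{AYZ95}. Color $U$ uniformly at random with $\ell$ colors. With probability at least $e^{-\ell}$, a fixed optimal set has exactly one vertex $x_i^*$ of each color $i$, so $O_k(\log n)$ trials suffice. Guess the \emph{pattern} $Q$, the graph on $[\ell]$ in which $ij$ is an edge when $w(x^*_i,x^*_j)>0$. An \emph{assignment} gives each index $i$ a vertex $x_i$ of color $i$, and has value
\[
f(x)=\sum_i a(x_i)-\sum_{ij\in E(Q)}w(x_i,x_j).
\]
This is at least the cost in~\eqref{eq:cover}, with equality at $x^*$. So it suffices to find an assignment with $f(x)\le f(x^*)$.

\begin{lemma}\label{lem:lists}
Suppose a set of indices is divided into $t$ groups, each with a list of at most $M$ partial assignments. Consider a sum of $O_k(1)$ integer terms of absolute value at most $W$, each depending on at most two of these indices. We can minimize it over all choices of one member from each list in time $M^{ct}W^{O(1)}$.
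\end{lemma}
\begin{proof}
Form the complete $t$-partite graph on the lists. Assign each term to one pair of groups that covers its indices, and weight each edge by the sum of the terms assigned to its pair. We need a $t$-clique of minimum weight. If only an unweighted algorithm is available, guess the $\binom t2$ edge weights of that clique, and keep between each two lists only the edges of the guessed weight.
\end{proof}

The next lemma tells us how to build short lists.

\begin{lemma}\label{lem:units}
Let $Q$ be a graph in which each vertex is designated \emph{high} or \emph{low}. Its vertices can be partitioned into two sets $A,I$ and a collection of \emph{units} such that:
\begin{enumerate}
\item the vertices of $A$ are high, $|A|\le|I|$, and every neighbor of a vertex of $I$ lies in $A$;
\item each unit is a single high vertex, or is spanned by a star with a low center and at least one leaf.
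\end{enumerate}
\end{lemma}
\begin{proof}
The low vertices that have a low neighbor induce a graph without isolated vertices. A minimal edge cover partitions them into stars, which we take as units.

Let $Z$ be the set of the other low vertices. All their neighbors are high. Choose a maximal $I\subseteq Z$ with $|N(I)|\le|I|$, and let $A=N(I)$. By maximality, each nonempty $I'\subseteq Z\setminus I$ has more than $|I'|$ neighbors outside $A$. By Hall's theorem, $Z\setminus I$ can be matched into the high vertices outside $A$. Each matched pair is a unit, and so is each remaining high vertex outside $A$.
\end{proof}

\begin{theorem}\label{thm:sparse}
If there are at most $m$ edges, where $m\ge n-1$, then~\eqref{eq:cover} can be minimized in time $m^{c\ell/2+O(1)}W^{O(1)}$.
\end{theorem}
\begin{proof}
Call a vertex high if it lies on more than $\sqrt m$ edges, and low otherwise. There are at most $2\sqrt m$ high vertices. Guess which of the $x^*_i$ are high, and apply Lemma~\ref{lem:units} to $Q$.

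Guess $x^*_i$ for all $i\in A$, in $O_k(m^{|A|/2})$ ways. Each index of $I$ now interacts only with fixed vertices, so we choose its best vertex by a scan. There remain $\ell'\le\ell-2|A|$ indices, partitioned into units.

For a star with a low center and $j\ge1$ leaves, list all assignments that send the center to a low vertex and the leaves to its neighbors. Writing $\deg$ for the number of incident edges, their number is at most
\[
\sum_{v\text{ low}}\deg(v)^j\le m^{(j-1)/2}\sum_v\deg(v)\le2m^{(j+1)/2}.
\]
So every unit with $r$ indices has a list of size at most $2m^{r/2}$ that contains the restriction of $x^*$.

Write down the remaining indices unit by unit, with centers first, and split this sequence into $t$ consecutive groups of size at most $\lceil\ell'/t\rceil$. A group may have an incomplete star at either end. Adding its center, or one of its leaves, makes it a star of the above kind again. Hence each group has a list of size $M=O_k(m^{(\ell'/t+3)/2})$ containing the restriction of $x^*$.

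Now apply Lemma~\ref{lem:lists}. Since $c\ge1/2$, the total exponent of $m$ is at most
\[
\frac{|A|}2+\frac{c(\ell-2|A|)}2+O(1)\le\frac{c\ell}2+O(1).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:degree}
If each vertex of $U$ lies on at most $\Delta$ edges, where $\Delta\ge 1$, then~\eqref{eq:cover} can be minimized in time $\Delta^{c\ell}(n\Delta)^{O(\sqrt\ell)}W^{O(1)}$.
\end{theorem}
\begin{proof}
The function $f$ is a sum over the components of $Q$, so we treat each component separately. In a spanning tree of the component, choose a nonempty set of $O(\sqrt\ell)$ indices whose removal leaves subtrees of size at most $\sqrt\ell$. Guess $x^*$ on these indices.

Each subtree is adjacent to a guessed index. By following its edges, we obtain for a subtree of size $r$ a list of at most $\Delta^r$ assignments that contains the restriction of $x^*$. Distribute the subtrees greedily among $t$ groups of size at most $\ell/t+\sqrt\ell$, and apply Lemma~\ref{lem:lists}.
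\end{proof}

\section{Putting It Together: The Complexity of $k$-cut}\label{sec:final}

We first complete the reduction. Note that $k^{14/15}\log k=O(k^{0.94})$.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
For each graph $G'$ from Theorem~\ref{thm:shrink}, list the maps $\beta$ from Theorem~\ref{thm:hosts}. For each $\beta$, guess vertices $z_1,\dots,z_h$ with $\beta(z_i)=i$. Let $B$ be the set of edges of $G'$ between different classes of $\beta$. Output the \pvc instance on $G'-B$ with $\ell=k-h$ and $U=V(G')\setminus\{z_1,\dots,z_h\}$. All this takes time $n^{O(k^{0.94})}$.

A solution $X$ of this instance gives a $k$-cut whose parts are the individual vertices of $X$ and the nonempty sets $\beta^{-1}(i)\setminus X$. Its weight is $w(B)$ plus the cost of $X$, and it lifts to a $k$-cut of $G$ of the same weight.

With probability at least $1/2$, there is a branch in which $G'$ has a $k$-cut $K$ of weight $\lambda_k(G)$ with $h$ hosts, $\beta$ fits $K$, and each $z_i$ lies in its host. In that branch, taking $X$ to be the vertices outside the hosts gives $K$. So the lightest cut obtained from optimal solutions of the instances is a minimum $k$-cut. Repeating $O(\log n)$ times gives high probability.
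\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:approx} and Corollary~\ref{cor:small} follow from the case $c=\omega/3$ of the next statement.

\begin{theorem}\label{thm:formal}
Let $c\ge1/2$ be a clique exponent. With high probability, we can find:
\begin{enumerate}
\item a minimum $k$-cut in time $m^{ck/2}\,n^{O(k^{0.94})}$, if the weights are polynomially bounded;
\item a $k$-cut of weight at most $(1+\eps)\lambda_k$ in time $\eps^{-ck}\,n^{O(k^{0.94})}$, if $1/\eps\ge1$ is polynomially bounded;
\item a minimum $k$-cut in time $\lambda_k^{ck}\,n^{O(k^{0.94})}$, if $\lambda_k$ is polynomially bounded. For a simple unweighted graph, this is at most $(m/n)^{ck}\,n^{O(k^{0.94})}$.
\end{enumerate}
If $c$ is a weighted clique exponent, then the first bound holds for arbitrary weights.
\end{theorem}
\begin{proof}
A minor of $G$ has at most $m$ edges, and its total weight is at most that of $G$. So the first bound, for both kinds of exponent, follows by applying Theorem~\ref{thm:sparse} to each instance of the reduction.

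For the second bound, it suffices to solve the instance in the correct branch with additive error $\eps\lambda_k$. Its optimum is at most $\lambda_k$, so we may remove from $U$ all vertices with $a(v)>\Lambda$. Round each $a(v)$ and $w(u,v)$ down to a multiple of $\delta=\eps\Lambda/(4k^2)$. This changes the cost of any set in~\eqref{eq:cover} by at most $k^2\delta$. Hence an optimum of the rounded instance has error at most $2k^2\delta\le\eps\lambda_k$. In units of $\delta$, all values are now integers of size at most $4k^2/\eps$, and each vertex of $U$ lies on at most $4k^2/\eps$ edges. Apply Theorem~\ref{thm:degree}.

For the third bound, take $\eps=1/(\Lambda+1)$. The cut found has integer weight below $\lambda_k+1$, so it is minimum. In a simple unweighted graph, cutting off the $k-1$ vertices of least degree shows that $\lambda_k\le2km/n$.
\end{proof}

Finally we show that the leading exponents are tight. The construction is the standard one~\cite{DEF03,GLL18b}; we include it to track $m$ and $\lambda_k$.

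\begin{theorem}\label{thm:converse}
Let $c>0$. Suppose one of the three tasks in Theorem~\ref{thm:formal} can be solved for all $k$, in time $m^{ck/2}n^{o(k)}$, $\eps^{-ck}n^{o(k)}$ or $\lambda_k^{ck}n^{o(k)}$ respectively. Then every $c'>c$ is a clique exponent. If the first bound holds for arbitrary weights, then every $c'>c$ is a weighted clique exponent.
\end{theorem}
\begin{proof}
Let $F$ be a graph on $N$ vertices with positive weights, weighted degrees $d(v)$, and maximum weighted degree $d$. Let $D=kd+1$. Add a vertex $z$, and join it to each $v$ by an edge of weight $D-d(v)$.

Consider a $k$-cut, and let $X$ be the set of vertices outside the part of $z$. If $|X|\ge k$, the weight of the cut is at least $k(D-d)>(k-1)D$. Otherwise $|X|=k-1$, and the weight is $(k-1)D-w(F[X])$. So a minimum $k$-cut identifies $k-1$ vertices that span the greatest weight.

For unit weights, these vertices form a clique if $F$ has one of size $k-1$. The new graph has $O(N^2)$ edges and $\lambda_k\le k^2N$, and an approximation with $\eps=1/(k^2N+1)$ is exact. Each of the assumed algorithms therefore finds a $(k-1)$-clique in time $N^{ck+o(k)}$. This is $O(N^{c'(k-1)})$ for large $k$. For minimum-weight clique, first replace each weight $w(e)$ by $C-w(e)$, with $C$ large enough that every $(k-1)$-clique outweighs every other set of $k-1$ vertices.
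\end{proof}

We may pad this construction with new vertices, joined to $z$ and to each other by edges of weight $kD$, since no minimum $k$-cut uses such an edge. This gives instances with $m=\Theta(N^2)=\Theta(n^\gamma)$ for any $\gamma\in[1,2]$. So the leading exponent in Theorem~\ref{thm:main} cannot be lowered at any single density without lowering the exponent $\omega/3$ for clique.

\end{document}
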